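\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\fS{\mathfrak S}
\def\cS{\mathscr S_\omega}
\def\rS{\overline{\mathscr S}_\omega}
\def\dS{\widetilde{\mathscr S}_\omega}
\def\hS{\mathscr S^{+}_\omega}
\def\cA{\mathscr A_\omega}
\def\cU{\mathscr U_\omega}
\def\cL{\mathscr L}
\def\cO{\mathcal O}
\def\cB{\mathcal B}
\def\cF{\mathcal F}
\def\bS{\mathbb S}
\def\bT{\mathbb T}
\def\bP{\mathbb P}
\def\bZ{\mathbb Z}
\def\SL{{\rm SL}_n}
\def\tr{{\rm tr}_\lambda}
\def\wt{{\rm wt}}
\def\id{{\rm id}}
\def\sd{\mathsf d}
\def\ba{{\bf a}}
\def\bb{{\bf b}}
\newcommand{\rev}[1]{\overleftarrow{#1}}

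\begin{document}

\title{Reduced stated ${\rm SL}_n$-skein algebras are quantum cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fS$ be a triangulable pb surface without interior punctures, with at least two punctures on each component. Huang and Wang embedded the projected stated $\SL$-skein algebra of $\fS$ in a quantum cluster algebra $\cA(\fS)$, and conjectured that it equals both $\cA(\fS)$ and the quantum upper cluster algebra $\cU(\fS)$. We prove this conjecture for every $n$, over every commutative domain and for every value of the quantum parameter. The equality with $\cU(\fS)$ needs no assumption on the number of punctures. We also show that the projection can be dropped: the quantum trace of the reduced stated $\SL$-skein algebra is injective whenever each component of the surface has non-empty boundary, interior punctures being allowed. This proves a conjecture of L\^e and Yu for all such surfaces.
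\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We fix $n\ge2$ and a commutative domain $R$ with a unit $\omega^{1/2}$, and put $q=\omega^{n^2}$. The universal example is $R_0=\bZ[\omega^{\pm1/2}]$. Our conventions for skein relations and quantum seeds are those of \cite{HW}.

\subsection{Skein algebras and quantum cluster algebras}
A quantum seed determines a quantum cluster algebra $\mathscr A$ and a quantum upper cluster algebra $\mathscr U\supset\mathscr A$ \cite{BZ}. The first is generated by the cluster variables and the inverses of the frozen ones. The second is the intersection of the quantum tori of all seeds. Deciding when they agree is a problem going back to \cite{BFZ}. We study it for the Fock--Goncharov seeds \cite{FG} of $\SL$-local systems on a surface.

A \emph{pb surface} $\fS$ is a compact oriented surface with a finite set of \emph{punctures} removed, at least one from each boundary circle. We call it \emph{bordered} if each component has non-empty boundary. The disk with $k$ boundary punctures is the polygon $\bP_k$. L\^e and Sikora \cite{LS} defined the stated $\SL$-skein algebra $\cS(\fS)$. L\^e and Yu \cite{LY23} defined its reduced quotient $\rS(\fS)$ and, for each triangulation $\lambda$, a quantum trace map $\tr$ from $\rS(\fS)$ to a quantum torus. They conjectured that $\tr$ is injective \cite[\S1.2]{LY23}.

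Huang and Wang \cite{HW} worked with the projected algebra $\dS(\fS)=\rS(\fS)/\ker\tr$. For $\fS$ without interior punctures they constructed $\cA(\fS)\subset\cU(\fS)$ in its skew-field of fractions. Their main theorem is
\begin{equation}\label{eq-HW}
\dS(\fS)\subset\cA(\fS)\quad\text{if each component of $\fS$ has at least two punctures.}
\end{equation}
Under the same hypothesis they conjectured that $\dS(\fS)=\cA(\fS)=\cU(\fS)$ \cite[Conjecture~1.5]{HW}.

\subsection{The injectivity of the quantum trace map}
Our first result identifies the projected algebra with the reduced one.

\begin{theorem}[Theorem~\ref{thm-inj}]\label{intro-inj}
Let $\fS$ be a bordered triangulable pb surface, possibly with interior punctures. Then $\tr$ is injective for every triangulation $\lambda$. Hence $\rS(\fS)=\dS(\fS)$, and this algebra is a domain.
\end{theorem}

Injectivity was known for $n=2$ \cite{BW,CL}, and for $n=3$ and for polygons \cite{LY23}.

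\subsection{The equality of the skein algebra and the quantum (upper) cluster algebra}
Our main theorem turns \eqref{eq-HW} into an equality.

\begin{theorem}[Theorem~\ref{thm-main}]\label{intro-main}
Let $\fS$ be a triangulable pb surface without interior punctures. Then $\rS(\fS)=\cU(\fS)$. If each component of $\fS$ has at least two punctures, then
\[
\rS(\fS)=\dS(\fS)=\cA(\fS)=\cU(\fS).
\]
\end{theorem}

The algebra $\rS(\fS)$ is generated by finitely many stated arcs, and its definition commutes with base change. Together with \cite[Corollary~1.7]{HW}, this gives the following.

\begin{corollary}
For every triangulable $\fS$ without interior punctures, $\cU(\fS)$ is finitely generated, and it is obtained from the quantum upper cluster algebra over $R_0$ by applying $-\otimes_{R_0}R$. Conjectures~1.5 and~1.6 of \cite{HW} both hold.
\end{corollary}

For $n=2$ the conjecture follows from \cite{Mul,LY22}; see \cite{CLS,MQ} for surfaces with one puncture. For $n=3$ an inclusion of the type \eqref{eq-HW} is due to Ishibashi and Yuasa \cite{IY}. Ishibashi, Oya and Shen \cite{IOS} proved the commutative equality $\mathscr A=\mathscr U$ over $\mathbb C$ for surfaces with at least two punctures. The closest quantum result is that of Cao, Huang and Wang \cite{CHW}, who proved the conjecture for polygons. Ishibashi and Oya \cite{IO} proved an analogue for the quadrilateral and any simple group, at generic $q$. To our knowledge, for $n\ge3$ the quantum conjecture was open for every connected surface other than a polygon. We do not use \cite{CHW} or \cite{IOS}.

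The proof has three steps.
\begin{enumerate}
\item In \S\ref{sec-inj} we show that the highest weight subalgebra $\hS(\fS)\subset\cS(\fS)$ embeds in $\rS(\fS)$, and that $\rS(\fS)$ is a localization of it. This gives Theorem~\ref{intro-inj}, and it lets us lift equations from $\rS(\fS)$ to $\cS(\fS)$. The model is the comparison of $\rS(\fS)$ with Muller's algebra for $n=2$ in \cite{LY22}. Related highest weight algebras appear in \cite{IY,IO}.
\item In \S\ref{sec-loc} we show that a fraction becomes a skein after cutting along ideal arcs if and only if its denominator can be taken to be a product of quantum minors along these arcs.
\item In \S\ref{sec-eq} we show that an element of $\cU(\fS)$ becomes a skein after cutting along any triangulation, and then we remove the arcs one at a time. For suitable arcs $e,e'$, the algebra $\cS(\fS)$ is a tensor product of vector spaces on which left multiplication by minors along $e'$ and right multiplication by minors along $e$ act in different factors. This replaces the commutative codimension two argument of \cite{BFZ,IOS}.
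\end{enumerate}

Two questions are left open. We do not decide whether $\cA(\fS)=\cU(\fS)$ when a component has exactly one puncture. For surfaces with empty boundary, we only reduce the injectivity of $\tr$ to that of the splitting homomorphism (Remark~\ref{rem-closed}).

\section{Stated $\SL$-skein algebras and quantum trace maps}

We first state the results that we quote, and then prove a lemma on corner arcs. We write $x\doteq y$ if $x\in R^\times y$, and $\pi\colon\cS(\fS)\to\rS(\fS)$ for the projection.

\subsection{Weights and heights}
The components of $\partial\fS$ are called \emph{boundary edges}, and are oriented with $\fS$ on their left. The module $\cS(\fS)$ is spanned by stated web diagrams. Each endpoint of such a diagram has a state in $\{1,\dots,n\}$, and the endpoints on each boundary edge are ordered by height. In a product the left factor is on top. Reversing the orientation of all webs is an algebra automorphism $x\mapsto\rev x$. If $\fS$ is bordered, then $\cS(\fS)$ is a free $R$-module \cite{LS,LY23}.

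Let $\Lambda=\bZ^n/\bZ(1,\dots,1)$, with generators $w_1,\dots,w_n$ and form $\langle w_i,w_j\rangle=\delta_{ij}-1/n$. Define an involution by $w_i^*=-w_{n+1-i}$. The \emph{level} is the additive function $w_i\mapsto i-\frac{n+1}2$; it is invariant under $*$. Put
\[
I_k=\{n-k+1,\dots,n\},\qquad \varpi_k=\sum_{i\in I_k}w_i .
\]
Then $\varpi_1,\dots,\varpi_{n-1}$ is a basis of $\Lambda$. An endpoint with state $i$ has weight $w_i$ if its strand points toward the boundary, and weight $w_i^*$ otherwise. The skein relations preserve the total weight $\wt_c$ on each boundary edge $c$. \emph{Homogeneous} means homogeneous for all $\wt_c$.

The boundary relations let a crossing act on states by a triangular $R$-matrix. This gives the following \emph{height exchange relation} \cite{LS}, \cite[\S4]{LY23}. Let $a,b$ be endpoints of a stated diagram $D$ on one boundary edge, consecutive in height, with $a$ before $b$ along the edge. Let $D'$ be $D$ with these two heights exchanged. Then
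\begin{equation}\label{eq-height}
D=q^{\pm\langle\wt(a),\wt(b)\rangle}D'+\sum_{m>0}c_mD'_m,\qquad c_m\in R,
\end{equation}
where $D'_m$ is $D'$ with the state of $a$ lowered by $m$ and the state of $b$ raised by $m$. The sign depends only on which of $a,b$ is higher in $D$. The points $a,b$ need not be neighbors in the diagram, since endpoints at different heights slide past each other.

\subsection{Splitting, the bigon, and saturated systems}
Let $E$ be a set of disjoint interior ideal arcs, and let $\fS_E$ be $\fS$ cut along $E$. The \emph{splitting homomorphism} $\bS_E\colon\cS(\fS)\to\cS(\fS_E)$ cuts a diagram and sums over all states at the cut points. Any height order may be used on the cuts. The map can be computed one arc at a time, it descends to the reduced algebras, and it is injective on $\cS(\fS)$ if $\fS$ is bordered \cite{LS,LY23}.

The algebra $\cO=\cS(\bP_2)$ is the quantum coordinate ring of $\SL$, and its coproduct is given by splitting \cite{LS}. The generator $u_{ij}$ is the arc from the left edge, with state $i$, to the right edge, with state $j$. Let $M^I_J$ be the quantum minor with rows $I$ and columns $J$; its coproduct is $\sum_KM^I_K\otimes M^K_J$. The $u_{ij}$ with $i<j$ generate a Hopf ideal $\mathcal J$, which is stable under reversal. The quotient $\cB=\cO/\mathcal J$ has group-like elements $\chi_\mu$, $\mu\in\Lambda$, each a monomial in the $u_{ii}$. In $\cB$ we have $\chi_\mu\chi_\nu=\chi_{\mu+\nu}$ and
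\begin{equation}\label{eq-Borel}
\begin{gathered}
u_{ii}=\chi_{w_i},\qquad \rev u_{ii}=\chi_{w_i^*},\qquad M^I_{I_k}=\delta_{I,I_k}\chi_{\varpi_k},\\
\chi_\mu u_{ij}=q^{\pm\langle\mu,w_i-w_j\rangle}u_{ij}\chi_\mu\quad\text{(with a fixed sign)}.
\end{gathered}
\end{equation}

Let $f\colon\fS'\to\fS$ be an oriented embedding that sends boundary edges into boundary edges. If several edges go into one edge, we choose an order on them and stack their endpoints in blocks accordingly. This defines a linear map $f_*\colon\cS(\fS')\to\cS(\fS)$. It is an algebra homomorphism if distinct edges go into distinct edges. In particular, the strip around a properly embedded oriented arc $b$ gives a linear map
\[
\kappa_b\colon\cO\to\cS(\fS),\qquad \cO_b:=\kappa_b(\cO).
\]
If both ends of $b$ lie on one edge, we put the initial block above the terminal one.

Disjoint properly embedded arcs $b_1,\dots,b_r$ in a bordered surface form a \emph{saturated system} if each complementary region contains exactly one puncture and the family is maximal with this property. By a theorem of L\^e and Sikora (see \cite[Theorem~6.2]{LY23}), the embedding of the $r$ strips, with a suitable order of the blocks, then induces a linear isomorphism
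\begin{equation}\label{eq-saturated}
\Phi\colon\cO^{\otimes r}\xrightarrow{\ \sim\ }\cS(\fS).
\end{equation}

\subsection{Quantum trace maps and quantum seeds}
Let $\lambda$ be a triangulation. We write $\fS_\lambda$ and $\bS_\lambda$ for the result of cutting along all its interior edges. Let $Q=Q_\lambda$ be the signed adjacency matrix of the Fock--Goncharov quiver, whose vertices are called \emph{small vertices}. The target of $\tr$ is a quantum torus with one generator $Z_v$ for each small vertex $v$. The trace of a triangle is injective. In general $\tr$ is $\bS_\lambda$ followed by the tensor product of the traces of the faces, where the torus of $\fS$ is embedded in that of $\fS_\lambda$ by pulling back exponents \cite{LY23}.

Suppose that $\fS$ has no interior punctures. Then the image of $\tr$ lies in a smaller quantum torus $\bT_\lambda$ with generators $A_v$. It contains every $A_v$, and it contains $A_v^{-1}$ for $v\in\partial\fS$ \cite{LY23}. Weyl-ordered monomials are related by
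\begin{equation}\label{eq-ZA}
Z^{\bf k}=A^{{\bf k}H/n},
\end{equation}
where $H(u,v)=Q(u,v)$ unless $u,v$ lie on one boundary edge. The algebra $\dS(\fS)$ is an Ore domain, and its skew-field of fractions $\cF(\fS)$ is that of each $\bT_\lambda$ \cite[\S2]{HW}.

\begin{theorem}[{\cite[Theorems~1.1--1.3]{HW}}]\label{thm-HW}
Let $\fS$ be triangulable without interior punctures.
\begin{enumerate}[label={\rm(\alph*)}]
\item The matrix $Q_\lambda$ and the $A_v$ form a quantum seed in $\cF(\fS)$, with the vertices on $\partial\fS$ frozen. The seeds of all triangulations lie in one mutation class, which defines $\cA(\fS)$ and $\cU(\fS)$.
\item We have $\dS(\fS)\subset\cU(\fS)$.
\item If each component has at least two punctures, then $\dS(\fS)\subset\cA(\fS)$.
\end{enumerate}
\end{theorem}

These statements pass from $R_0$ to $R$ by specializing the tori and the exchange relations. For a mutable vertex $v$ put $\bb_v=Q(v,*)$ and $X_v=Z_v^n=A^{\bb_v}$. Compatibility of the seed and the exchange relation take the form
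\begin{equation}\label{eq-exchange}
X_vA^{\ba}=q^{-2a_v}A^{\ba}X_v,\qquad A_v'=A^{\bf c}(1+qX_v)\quad\text{with }c_v=-1.
\end{equation}

\subsection{Corner arcs}
Let $p$ be a boundary puncture of a triangulable surface. A corner arc at $p$ has its \emph{first end} on the edge that begins at $p$, and its \emph{second end} on the edge that ends at $p$. These edges may coincide. The direction from the first end to the second is counterclockwise around $p$. If the states at these ends are $i$ and $j$ respectively, we call $j-i$ the \emph{defect} of the arc. The ideal $\ker\pi$ is generated by the \emph{bad arcs}, which are the corner arcs of positive defect, with either orientation.

A \emph{nest} in a diagram $D$ is a family of parallel corner arcs at $p$ which is the whole intersection of $D$ with a half-disk around $p$.

\begin{lemma}\label{lem-nest}
\begin{enumerate}[label={\rm(\alph*)}]
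\item If $D$ has a nest of positive total defect, then $\pi(D)=0$.
\item Suppose that, in \eqref{eq-height}, $a$ or $b$ belongs to a nest all of whose arcs have defect zero. Then $\pi(D'_m)=0$ for all $m>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first ends of a nest precede all other endpoints on their edge, and its second ends follow all others. So in \eqref{eq-height}, if $b$ is a first end of the nest then so is $a$, and if $a$ is a second end then so is $b$.

(a) It follows that no term of \eqref{eq-height} decreases the total defect of the nest. Use \eqref{eq-height} repeatedly to lift the arcs of the nest, one after another, above the rest of $D$. Each resulting term is a product of stated corner arcs of positive total defect with another diagram. One of these arcs is bad.

(b) Either $a$ is a first end or $b$ is a second end. Take the smaller nest whose outermost arc contains that endpoint. Its total defect in $D'_m$ is $m$ or $2m$, so (a) applies.
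\end{proof}

Let $\kappa_p$ be the map $\kappa_b$ for the counterclockwise corner arc $b$ at $p$. The strands of a monomial in $\cO$ lie at different heights, so any one of them can be drawn closest to $p$. By Lemma~\ref{lem-nest}(a), $\pi\kappa_p$ therefore factors through $\cB$. Put $K_p^\mu=\pi\kappa_p(\chi_\mu)$. This element has weight $\mu^*$ at its first ends and $\mu$ at its second ends. Lemma~\ref{lem-nest}(b) gives
\begin{equation}\label{eq-K}
K_p^0=1,\qquad K_p^\mu K_p^\nu\doteq K_p^{\mu+\nu},\qquad K_p^\mu x\doteq xK_p^\mu\quad\text{for homogeneous }x\in\rS(\fS).
\end{equation}
Let $\mathsf K(\fS)$ be the group of units generated by $R^\times$ and all $K_p^\mu$.

\section{The injectivity of the quantum trace map}\label{sec-inj}

In this section $\fS$ is triangulable and bordered, and may have interior punctures. We realize $\rS(\fS)$ as a localization of a subalgebra of $\cS(\fS)$.

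\subsection{The highest weight subalgebra}
Splitting off a bigon along a boundary edge $c$ gives a coaction $\Delta_c\colon\cS(\fS)\to\cS(\fS)\otimes\cO$, where the cut is the left edge of the bigon. Let $\rho_c$ be its composite with $\cO\to\cB$. Since $u_{ij}=\rev u_{ij}=0$ in $\cB$ for $i<j$, a homogeneous $x$ satisfies
\begin{equation}\label{eq-rho}
\rho_c(x)=x\otimes\chi_{\wt_c(x)}+(\text{terms whose first factor has larger level at }c).
\end{equation}
The $\rho_c$ commute. Together they make $\cS(\fS)$ a comodule algebra over $\mathbf B=\bigotimes_c\cB$, with coaction $\rho$.

\begin{definition}
A homogeneous $x\in\cS(\fS)$ is \textbf{highest} if $\rho_c(x)=x\otimes\chi_{\wt_c(x)}$ for every $c$. The highest elements span a subalgebra $\hS(\fS)$.
\end{definition}

Let $b$ be a properly embedded arc from an edge $c$ to an edge $c'$. Splitting its strip near both ends gives
\begin{equation}\label{eq-minor}
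\rho\bigl(\kappa_b(M^I_J)\bigr)=\sum_{I',J'}\kappa_b(M^{I'}_{J'})\otimes(\rev M{}^{I'}_I)_c\,(M^{J'}_J)_{c'},
\end{equation}
where the subscripts indicate tensor factors of $\mathbf B$. By \eqref{eq-Borel}, the elements
\[
\sd_{b,k}=\kappa_b(M^{I_k}_{I_k}),\qquad 1\le k<n,
\]
are highest. For the counterclockwise corner arc at $p$ we write $\sd_{p,k}$, so that $\pi(\sd_{p,k})=K_p^{\varpi_k}$. Let $G_\emptyset\subset\hS(\fS)$ be the monoid generated by $R^\times$ and all $\sd_{p,k}$.

\begin{theorem}\label{thm-inj}
Let $\fS$ be a bordered pb surface with a triangulation $\lambda$.
\begin{enumerate}[label={\rm(\alph*)}]
\item For each $x\in\rS(\fS)$ there is $g\in G_\emptyset$ such that $x\pi(g)$ and $\pi(g)x$ lie in $\pi(\hS(\fS))$.
\item The map $\pi$ is injective on $\hS(\fS)$, and $\tr$ is injective on $\rS(\fS)$.
\end{enumerate}
\end{theorem}

\subsection{Lifting to highest elements}

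\begin{lemma}\label{lem-lift}
For each stated diagram $D$ there are a highest element $y$ and $t\in\mathsf K(\fS)$ with $\pi(y)=\pi(D)t$.
\end{lemma}

\begin{proof}
For a group-like $\chi=\bigotimes_c\chi_{\mu_c}\in\mathbf B$, let $R_\chi$ be the corresponding comodule of rank one. Call an element $z$ of a $\mathbf B$-comodule \emph{semi-invariant} if its coaction is $z\otimes\chi$ for such a $\chi$. The semi-invariant elements of $\cS(\fS)$ are the highest ones.

Let $V_c$ be the comodule with basis $v_1,\dots,v_n$ and coaction $v_j\mapsto\sum_iv_i\otimes(u_{ij})_c$. Define $\rev V_c$ in the same way using $\rev u_{ij}$. Varying the states of $D$ gives a comodule map $\phi\colon W\to\cS(\fS)$. Here $W$ is a tensor product with one factor $V_c$ or $\rev V_c$ for each endpoint, in order of decreasing height, and $D=\phi(w)$ for a basis tensor $w$. We claim:
\begin{quote}
for every such tensor product $W$ and every basis tensor $w$, there is a semi-invariant $z\in W\otimes\cS(\fS)$ with $(\id\otimes\pi)(z)=w\otimes t$ for some $t\in\mathsf K(\fS)$.
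\end{quote}
The lemma follows by applying $\phi\otimes\id$ to $z$ and multiplying the two factors.

Let $W=\rev V_c$ and $w=v_j$. Put $k=n-j$, so that $I_{k+1}=\{j\}\cup I_k$. Let $p$ be the initial puncture of $c$, and put $\mathsf m_I=\kappa_p(M^I_{I_k})$ for $|I|=k$. Let $\bigwedge^kW$ be the quantum exterior power, with its basis $v_I$. By \eqref{eq-minor} and \eqref{eq-Borel}, $v_I\otimes1\mapsto\mathsf m_I$ is a comodule map $\bigwedge^kW\otimes R_\chi\to\cS(\fS)$ for a suitable $\chi$. The quantum Laplace expansion gives a comodule map
\[
{\textstyle\bigwedge^{k+1}}W\to W\otimes{\textstyle\bigwedge^k}W,\qquad
v_I\mapsto\sum_{i\in I}\varepsilon_{i,I}\,v_i\otimes v_{I\setminus\{i\}},\qquad \varepsilon_{i,I}\in R^\times .
\]
Since $v_{I_{k+1}}$ is semi-invariant, so is
\[
z=\sum_{i\in I_{k+1}}\varepsilon_{i,I_{k+1}}\,v_i\otimes\mathsf m_{I_{k+1}\setminus\{i\}} .
\]
We have $\pi(\mathsf m_I)=\delta_{I,I_k}K_p^{\varpi_k}$, so $(\id\otimes\pi)(z)\doteq v_j\otimes K_p^{\varpi_k}$. Reversing orientations handles $W=V_c$.

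Now let $W=W_1\otimes W_2$ and $w=w'\otimes w''$, where $W_1$ is a single factor. By induction we have semi-invariants $z_1,z_2$ for $w',w''$, with group-likes $\chi',\chi''$ and units $t_1,t_2$. The last relation in \eqref{eq-Borel} shows that rescaling the $v_i$ by powers of $q^{1/n}$ gives a comodule isomorphism $R_{\chi''}\otimes W_1\cong W_1\otimes R_{\chi''}$. Let $z$ be the image of $1$ under the composite of comodule maps
\begin{align*}
R_{\chi''}\otimes R_{\chi'}&\xrightarrow{z_1}R_{\chi''}\otimes W_1\otimes\cS(\fS)\cong W_1\otimes R_{\chi''}\otimes\cS(\fS)\\
&\xrightarrow{z_2}W_1\otimes W_2\otimes\cS(\fS)\otimes\cS(\fS)\xrightarrow{\rm mult}W\otimes\cS(\fS).
\end{align*}
Then $z$ is semi-invariant and $(\id\otimes\pi)(z)\doteq w\otimes t_2t_1$.
\end{proof}

\subsection{Splitting highest elements}
The next lemma is a basis-free form of the leading term argument of \cite{BW}. Let $e$ be an interior ideal arc, with copies $e',e''$ in $\fS_e$. For homogeneous $x$ we have $\bS_e(x)=\sum_\mu y_\mu$, where $y_\mu$ is homogeneous of weight $\mu$ on $e'$ and $\mu^*$ on $e''$.

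\begin{lemma}\label{lem-top}
Let $x$ be highest, and let $\mu$ have maximal level among the weights with $y_\mu\ne0$. Then $y_\mu$ is highest.
\end{lemma}

\begin{proof}
For a boundary edge $c$ of $\fS$, the map $\rho_c$ commutes with $\bS_e$ and preserves $\wt_{e'}$. So $y_\mu$ satisfies the condition at $c$.

Put $y=\bS_e(x)$. Both $\Delta_{e'}(y)$ and $\Delta_{e''}(y)$ are obtained by splitting $x$ along two parallel copies of $e$. Hence they agree up to a rotation of the bigon. Since $\Delta_{e''}$ preserves $\wt_{e'}$, their first tensor factors have level at $e'$ at most that of $\mu$. The same is then true of $\Delta_{e'}(y_\mu)$, which is the component of $\Delta_{e'}(y)$ of weight $\mu^*$ on $e''$. By \eqref{eq-rho}, $\rho_{e'}(y_\mu)=y_\mu\otimes\chi_\mu$. The argument for $e''$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-inj}]
(a) Write $x$ as a combination of diagrams $D_i$, and take $t_i$ from Lemma~\ref{lem-lift}. Since the $\varpi_k$ form a basis of $\Lambda$, there is $g\in G_\emptyset$ with $t_i^{-1}\pi(g)\in\pi(G_\emptyset)$ for all $i$. By \eqref{eq-K}, this $g$ works on both sides.

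(b) We first show that $\tr\circ\pi$ is injective on $\hS(\fS)$. As $\cS(\fS)$ is free, we may assume that $R$ is a field. Tensor products of injective maps are then injective. So it suffices to show that $\bS_\lambda\pi(x)\ne0$ for each highest $x\ne0$. We use induction on the number of interior edges of $\lambda$.

The extended quantum trace of $\cS(\bP_3)$ is injective \cite[Theorem~13.1]{LY23}. It is defined by attaching a triangle to each side, leading the webs counterclockwise around a corner of each attached triangle, and applying the reduced trace of the resulting hexagon. Cutting off the attached triangles shows that it factors through $(\pi\otimes\id)\circ\rho$. Thus $(\pi\otimes\id)\circ\rho$ is injective for $\bP_3$, and hence for any disjoint union of triangles. It sends a highest $x$ to $\pi(x)\otimes\chi$ with $\chi$ group-like. This settles the case without interior edges.

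Otherwise, choose an interior edge $e$. Then $\bS_e(x)\ne0$, so by Lemma~\ref{lem-top} it has a non-zero highest component $y_\mu$. By induction the image of $y_\mu$ in $\rS(\fS_\lambda)$ is non-zero. That image is the component of $\bS_\lambda\pi(x)$ of weight $\mu$ on $e'$, which completes the induction.

Now let $R$ be arbitrary and $\tr(x)=0$. By (a), $x\pi(g)=\pi(y)$ with $y\in\hS(\fS)$. Then $\tr\pi(y)=0$, so $y=0$. Since $\pi(g)$ is a unit, $x=0$.
\end{proof}

\begin{remark}\label{rem-closed}
If $\fS$ is connected and triangulable with empty boundary, every element of $\cS(\fS)$ is highest and Lemma~\ref{lem-top} still applies. With Theorem~\ref{thm-inj} for $\fS_e$, it shows that $\ker\tr=\ker\bigl(\bS_e\colon\cS(\fS)\to\cS(\fS_e)\bigr)$ for any $e\in\lambda$.
\end{remark}

\section{Splitting homomorphisms and localization}\label{sec-loc}

From now on $\fS$ is triangulable without interior punctures. By Theorem~\ref{thm-inj} we may regard $\hS(\fS)$ as a subalgebra both of $\cS(\fS)$ and of $\rS(\fS)\subset\cF(\fS)$.

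A \emph{cut system} is a set $E$ of interior edges of some triangulation $\lambda$. Since $\tr$ factors through $\bS_E$, the map $\bS_E$ is injective on $\rS(\fS)$. So it extends to an embedding $\cF(\fS)\to\cF(\fS_E)$. Define
\[
\cL_E=\{x\in\cF(\fS)\mid\bS_E(x)\in\rS(\fS_E)\}.
\]

Fix an orientation of each interior ideal arc $e$. Let $b(e)$ be the properly embedded arc obtained by sliding each end of $e$ off its puncture, into the boundary edge that ends at that puncture. Put $\sd_{e,k}=\sd_{b(e),k}$. Let $G_E\subset\hS(\fS)$ be the monoid generated by $G_\emptyset$ and the $\sd_{e,k}$ with $e\in E$. We will prove the following description of $\cL_E$.

\begin{theorem}\label{thm-loc}
Let $E$ be a cut system.
\begin{enumerate}[label={\rm(\alph*)}]
\item We have $\bS_E(G_E)\subset\mathsf K(\fS_E)$. In particular, $G_E$ is commutative up to $R^\times$.
\item For $x\in\cF(\fS)$ the following are equivalent: {\rm(i)} $x\in\cL_E$; {\rm(ii)} $xg\in\hS(\fS)$ for some $g\in G_E$; {\rm(iii)} $gx\in\hS(\fS)$ for some $g\in G_E$.
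\end{enumerate}
\end{theorem}

\subsection{Elongation}
Each $e\in E$ gives two \emph{new} boundary edges $c,\hat c$ of $\fS_E$, and we set $\hat{\hat c}=c$. The other boundary edges are \emph{old}. Let $c$ be any boundary edge of $\fS_E$. Its initial puncture $r_0$ lies over a puncture $p$ of $\fS$. Turn counterclockwise around $p$ from $c$ until $\partial\fS$ is reached, and let $r_0,\dots,r_m$ be the corners of $\fS_E$ that are passed. Put
\[
L_c^\mu=K_{r_0}^\mu\cdots K_{r_m}^\mu .
\]
The passage from the $K$'s to the $L$'s is unitriangular. So every element of $\mathsf K(\fS_E)$ has the form $\prod_cL_c^{\mu_c}$ up to $R^\times$.

We extend the left-turning elongation of \cite{LY23} to an embedding $\iota\colon\fS_E\to\fS$. Shrink $\fS_E$ away from its punctures, so that it meets each boundary edge in a short interval in the second half of that edge. Call the result the \emph{body}; it embeds in $\fS$. To the interval on a new edge $c$ attach a strip, the \emph{tail} of $c$. It leaves on the side of $\hat c$, runs along $\hat c$ to the initial puncture of $\hat c$, and turns counterclockwise around this puncture until it reaches $\partial\fS$. Tails that start earlier around a puncture are drawn closer to it, so all tails are disjoint. The union of the body and the tails is the image of $\iota$.

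\begin{lemma}\label{lem-tail}
Let $y\in\cS(\fS_E)$ be highest. For any order of blocks used to define $\iota_*$,
\[
\bS_E\,\pi\,\iota_*(y)\doteq\pi(y)\prod_{c\ {\rm new}}L_{\hat c}^{\wt_c(y)} .
\]
\end{lemma}

\begin{proof}
The arcs of $E$ cut the image of $\iota$ into the body and some bigons. The tail of $c$ gives one bigon at each corner occurring in $L_{\hat c}$. Let $f$ be the embedding of the body and these bigons into $\fS_E$. On each arc of $E$, choose a height order in which each passage of a tail forms a block. Then $\bS_E\iota_*(y)=f_*(\tilde y)$, where $\tilde y$ is obtained from $y$ by applying $\Delta_c$ once for each bigon in the tail of $c$, for every new $c$.

We treat the bigons one at a time. Around each puncture of $\fS$ we take the corners in clockwise order, and within a corner we move outward from the puncture. We claim that, without changing $\pi f_*(\tilde y)$, the application of $\Delta_c$ belonging to the current bigon can be replaced by a tensor factor $\chi_{\wt_c(y)}$, written as a monomial in the $u_{ii}$.

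Indeed, the bigons closer to the puncture in the same corner have been treated, so all their arcs have defect zero. If the current bigon carries a monomial with a factor $u_{ij}$, $i<j$, we draw that strand innermost in the bigon and get a nest of positive total defect. By Lemma~\ref{lem-nest}(a), $\pi f_*$ therefore depends only on the class in $\cB$ of the current factor. The current bigon is also the last untreated one in its tail. The claim now follows from coassociativity and $\rho_c(y)=y\otimes\chi_{\wt_c(y)}$.

We are left with $y$ in the body and nests of arcs of defect zero in the corners. By Lemma~\ref{lem-nest}(b), these arcs can be moved below the body and rearranged at the cost of a power of $q^{1/n}$. On each edge the endpoints of the body are consecutive in both position and height. So this power depends on a diagram in the body only through its weights, and it is the same for all diagrams in a homogeneous expression for $y$. The corner arcs give the stated product.
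\end{proof}

Let $c$ be a boundary edge of $\fS_E$ with initial puncture $r$. We apply Lemma~\ref{lem-tail} to $y=\sd_{r,k}$, with the initial block above the terminal one. If $c$ is old and begins at the puncture $p$ of $\fS$, then $\iota$ takes the corner arc at $r$ to the corner arc at $p$. If $c$ is the copy of $e\in E$ that begins at the terminal point of $e$, then $\iota$ takes this arc to $b(e)$. In the two cases we get
\begin{equation}\label{eq-split-d}
\bS_E(\sd_{p,k})\doteq L_c^{\varpi_k},\qquad
\bS_E(\sd_{e,k})\doteq L_c^{\varpi_k}L_{\hat c}^{\varpi_k^*}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm-loc}}
\begin{proof}
Part (a) follows from \eqref{eq-split-d} and the injectivity of $\bS_E$. It shows that each of (ii) and (iii) implies (i).

For the converse, grade $\rS(\fS_E)$ by the differences $\wt_{\hat c}-(\wt_c)^*$, one for each arc of $E$. Call the elements of degree zero \emph{matched}. All of $\bS_E(\rS(\fS))$ is matched. Consecutive factors of $L_c^\mu$ contribute matching weights to the two copies of the arc between them. Hence $\prod_cL_c^{\mu_c}$ is matched if and only if $\mu_{\hat c}=\mu_c^*$ for all new $c$. By \eqref{eq-split-d}, the matched elements of $\mathsf K(\fS_E)$ form the group generated by $\bS_E(G_E)$.

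Let $x\in\cL_E$, and write $x=ab^{-1}$ with $a,b\in\rS(\fS)$. The equation $\bS_E(x)\bS_E(b)=\bS_E(a)$ holds in a graded domain, so $\bS_E(x)$ is matched. By Theorem~\ref{thm-inj}(a) for $\fS_E$ and Lemma~\ref{lem-tail},
\[
\bS_E(x)=\sum_i\bS_E(s_i)\,t_i,\qquad s_i\in\rS(\fS),\quad t_i\in\mathsf K(\fS_E),
\]
with each $\bS_E(s_i)$ homogeneous. We may discard the terms in which $t_i$ is not matched. Then there is $g\in G_E$ with $t_i\bS_E(g)\in\bS_E(G_E)$ for all $i$. By \eqref{eq-K} and the injectivity of $\bS_E$, both $xg$ and $gx$ lie in $\rS(\fS)$. Theorem~\ref{thm-inj}(a) now gives (ii) and (iii).
\end{proof}

\begin{remark}
If $E$ consists of one loop $e$, the second formula in \eqref{eq-split-d} has three corner factors, whereas the corresponding formula in \cite[\S6.2]{HW} has two. This does not affect Theorem~\ref{thm-HW}. For loops, that formula is used only to carry cluster expressions from $\bP_3$ and $\bP_4$ to $\fS$, and this can be done directly.

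Indeed, let $\gamma$ be a stated arc joining distinct boundary edges, and let $P$ be the triangle or quadrilateral around it. By \cite[\S\S7.1--7.2]{HW}, in $P$ a non-zero $\gamma$ is a cluster variable times a Laurent monomial in the variables on the two sides that it meets. These variables stay frozen in $\fS$. The $Z$-exponents of $\tr(\gamma)$ vanish on the other sides and outside $P$. So by \eqref{eq-ZA}, the expansion of $\gamma$ in $\fS$ is obtained by pushing forward its $A$-exponents from $P$. By the quantum separation formula \cite{Tr}, a cluster variable of $P$ pushes forward to the cluster variable of $\fS$ given by the same mutations, times a monomial in the variables on identified sides of $P$. Each exponent of this monomial is a minimum of a sum minus the sum of the minima, hence non-negative. Thus $\gamma\in\cA(\fS)$.
\end{remark}

\section{The equality of skein algebras and quantum cluster algebras}\label{sec-eq}

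We can now prove the main theorem.

\begin{theorem}\label{thm-main}
Let $\fS$ be a triangulable pb surface without interior punctures. Then $\rS(\fS)=\cU(\fS)$. If each component has at least two punctures, both algebras equal $\cA(\fS)$.
\end{theorem}

Until the last proof of this section, $R$ is a field. We will show that
\[
\cU(\fS)\subset\bigcap_\lambda\cL_\lambda=\rS(\fS),
\]
where $\lambda$ runs over all triangulations. The inclusion is a statement about triangles. The equality is proved first for polygons and then in general.

\subsection{Triangle case}
For $x\in\bT_\lambda$ and a mutable vertex $v$, consider the following linear condition.
\begin{itemize}
\item[$(*_v)$] For each $m>0$, the sum of the terms of $x$ with exponent $a_v=-m$ lies in $\bT_\lambda\cdot\prod_{s=1}^m(1+q^{2s-1}X_v)$.
\end{itemize}
Every $x\in\cU(\fS)$ satisfies $(*_v)$; compare \cite[\S5]{BZ}. To see this, let $\bT'$ be the quantum torus on the $A_u$ with $u\ne v$. Both $\bT_\lambda$ and its mutation at $v$ are graded subrings of $\bigoplus_m{\rm Frac}(\bT')A_v^m$. The degree $-m$ part of the mutated torus is $\bT'(A'_v)^m$, and $(A'_v)^m=A^{m\bf c}\prod_{s=1}^m(1+q^{2s-1}X_v)$ by \eqref{eq-exchange}.

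Let ${\rm supp}(x)$ be the set of exponents $\ba$ occurring in $x$. Restricting $(*_v)$ to one coset of $\bZ\bb_v$ gives the following.
\begin{equation}\label{eq-string}
\parbox{0.82\textwidth}{If $\ba\in{\rm supp}(x)$ and $\ba+s\bb_v\notin{\rm supp}(x)$ for all $s>0$, then $\ba-m\bb_v\in{\rm supp}(x)$ for some $m\ge\max(0,-a_v)$.}
\end{equation}

The next lemma recovers the triangle case of \cite{CHW} by a direct argument. The inequalities in its proof are one of the three families of rhombus inequalities; compare \cite{GS}.

\begin{lemma}\label{lem-triangle}
Let $\fS$ be a disjoint union of triangles. If $x\in\bT_\lambda$ satisfies $(*_v)$ for every mutable $v$, then $x\in\rS(\fS)$.
\end{lemma}

\begin{proof}
Label the small vertices of each triangle by $(s,t)$ with $0\le t\le s\le n$, omitting the three corners, as in \cite[\S7.1]{HW}. The arrows leaving $(s,t)$ go to $(s-1,t)$, $(s,t-1)$ and $(s+1,t+1)$. So for an interior vertex
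\begin{equation}\label{eq-b}
\bb_{st}={\bf e}_{s+1,t+1}+{\bf e}_{s-1,t}+{\bf e}_{s,t-1}-{\bf e}_{s-1,t-1}-{\bf e}_{s+1,t}-{\bf e}_{s,t+1}.
\end{equation}
Call $(s,t)$ \emph{active} if $1\le t<s\le n$. The active vertices are the interior ones and those on the side $s=n$. Order them first by their triangle, then by $s$, then by $t$. We compare the active parts of exponents lexicographically, larger vertices being more significant. The most significant entry of $\bb_{st}$ is then the $+1$ at $(s+1,t+1)$.

\smallskip
\emph{Step 1: corner arcs.} For $j<i$ let $C_{ij}=\pi\kappa_p(u_{ij})$, where $p$ is the corner $(0,0)$ of one of the triangles. The path formula \cite[Theorem~10.5]{LY23}, in the notation of \cite[\S5.1]{HW}, reads
\[
C_{ij}=\sum_YZ^{n{\bf 1}_Y-{\bf k}_1},\qquad Z^{{\bf k}_1}=A_{(1,0)} .
\]
Here $Y$ is the set of small vertices on the left of a path from $i$ to $j$. Explicitly, put $Y_{ij}=\{(s,t)\mid s<i,\ t<j\}$. Then $Y$ runs over the lower sets of $Y_{ij}$, for the coordinatewise order, such that $Y_{ij}\setminus Y\subset\{s\ge j,\ t\ge1\}$. By \eqref{eq-ZA}, the exponent of the term of $Y$ at an active vertex is $a_{st}=\nabla(s,t)-\nabla(s+1,t+1)$, where
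\[
\nabla(s,t)={\bf 1}_Y(s,t)-{\bf 1}_Y(s-1,t)-{\bf 1}_Y(s,t-1)+{\bf 1}_Y(s-1,t-1).
\]
In particular $a_{nt}={\bf 1}_Y(n-1,t-1)-{\bf 1}_Y(n-1,t)\ge0$. For $Y=Y_{ij}$ we have $\nabla(s,t)=\delta_{si}\delta_{tj}$. The exponent of any other term is obtained from this one by subtracting $\sum_{v\in Y_{ij}\setminus Y}\bb_v$. Thus $C_{ij}$ has exactly one term with largest active part, and that part is
\begin{equation}\label{eq-lead}
{\bf e}_{ij}-{\bf e}_{i-1,j-1}\qquad(\text{omit the second vector if }j=1).
\end{equation}

\smallskip
\emph{Step 2: leading exponents.} Let $\mathscr V$ be the space of elements that satisfy every $(*_v)$ and have non-negative exponents on the sides $s=n$. For an active vertex $(i,j)$ put
\[
r_{ij}(\ba)=\sum_{h=0}^{n-i}a_{i+h,j+h}.
\]
Let $0\ne x\in\mathscr V$, and let $\bf l$ be the largest active part of an exponent of $x$. We claim that $r_{ij}({\bf l})\ge0$ at every active vertex. Fix a triangle. We prove the following stronger statement by descending induction on $i$:
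\begin{quote}
if $\ba\in{\rm supp}(x)$ agrees with $\bf l$ at all active vertices larger than those in row $s=i$ of this triangle, then $r_{ij}(\ba)\ge0$ for $1\le j<i$.
\end{quote}
For $i=n$ this holds by the definition of $\mathscr V$. Let $i<n$. For $s>0$, the active part of $\ba+s\bb_{ij}$ is larger than $\bf l$, so this exponent does not occur in $x$. By \eqref{eq-string}, $\ba'=\ba-m\bb_{ij}\in{\rm supp}(x)$ for some $m\ge-a_{ij}$. The vector $\bb_{ij}$ is supported in rows $\le i+1$, so the inductive hypothesis applies to $\ba'$. With \eqref{eq-b} it gives
\[
0\le r_{i+1,j+1}(\ba')=r_{i+1,j+1}(\ba)-m\le r_{i+1,j+1}(\ba)+a_{ij}=r_{ij}(\ba).
\]

\smallskip
\emph{Step 3: elimination.} The frozen variables are units of $\rS(\fS)$. After multiplying $x$ on the left by a monomial in them, we may assume $0\ne x\in\mathscr V$. By Step~2 we can form $C=\prod C_{ij}^{r_{ij}({\bf l})}\in\rS(\fS)$, the product being over all active vertices of all triangles. By \eqref{eq-lead}, $C$ has exactly one term with largest active part, and that part is $\bf l$. Hence there is a Laurent polynomial $z$ in the inactive variables such that all active parts in $x-zC$ are smaller than $\bf l$. The element $zC$ lies in $\rS(\fS)$, and it lies in $\mathscr V$ by Step~1 and Theorem~\ref{thm-HW}(b).

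The difference $r_{ij}(\ba)-a_{ij}$ depends only on more significant entries. So replacing $x$ by $x-zC$ either gives zero or lowers the tuple $(r_{ij}({\bf l}))$ of non-negative integers lexicographically. After finitely many steps we reach zero.
\end{proof}

\begin{proposition}\label{prop-U-in-L}
For every $\fS$ and every triangulation $\lambda$, we have $\cU(\fS)\subset\cL_\lambda$.
\end{proposition}

\begin{proof}
On $\bT_\lambda$ the map $\bS_\lambda$ pulls back $Z$-exponents to the faces. Let $v$ be interior to a face. Then $\bS_\lambda$ sends $X_v$ to $X_v$, and it preserves the exponent $a_v=\frac1n\sum_uk_uQ(u,v)$ of each monomial $Z^{\bf k}$. So it preserves $(*_v)$. Apply Lemma~\ref{lem-triangle} to $\fS_\lambda$.
\end{proof}

\subsection{Removing one arc}

\begin{lemma}\label{lem-product}
Each $\cO_b$ is a subalgebra of $\cS(\fS)$. If $b_1,\dots,b_r$ is a saturated system, listed in any order, then multiplication $\cO_{b_1}\otimes\cdots\otimes\cO_{b_r}\to\cS(\fS)$ is bijective.
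\end{lemma}

\begin{proof}
By \eqref{eq-height}, the span of all statings of a diagram does not depend on its height orders. So $\cO_b$ is spanned by all stated diagrams made of parallel copies of $b$, and it is closed under products.

Let $\Psi\colon\cO^{\otimes r}\to\cS(\fS)$ send $x_1\otimes\cdots\otimes x_r$ to $\kappa_{b_1}(x_1)\cdots\kappa_{b_r}(x_r)$. Let $F_d\subset\cO^{\otimes r}$ be the span of the monomials of total degree at most $d$. On a monomial, $\Psi$ and the isomorphism $\Phi$ of \eqref{eq-saturated} differ only in the height orders. Hence $\Psi(F_d)=\Phi(F_d)$. Since $F_d$ is finite-dimensional, $\Psi$ is injective on $F_d$. So $\Psi$ is bijective.
\end{proof}

\begin{definition}
A pair $(e',e)$ of interior ideal arcs is \textbf{independent} if there is a subspace $N\subset\cS(\fS)$ such that multiplication $\cO_{b(e')}\otimes N\otimes\cO_{b(e)}\to\cS(\fS)$ is bijective.
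\end{definition}

\begin{proposition}\label{prop-remove}
Let $E\cup\{e\}$ and $E\cup\{e'\}$ be cut systems, with $(e',e)$ independent. Then $\cL_{E\cup\{e\}}\cap\cL_{E\cup\{e'\}}\subset\cL_E$.
\end{proposition}

\begin{proof}
Let $x$ lie in the intersection. By Theorem~\ref{thm-loc} there are $h,h'\in G_E$, a monomial $g$ in the $\sd_{e,k}$, and a monomial $g'$ in the $\sd_{e',k}$, such that $xhg$ and $g'h'x$ lie in $\hS(\fS)$. Put $y=h'xh$. Then $a=g'y$ and $b=yg$ lie in $\hS(\fS)$, and $ag=g'b$.

We read this last equation in the unreduced algebra $\cS(\fS)$. Since $g\in\cO_{b(e)}$ and $g'\in\cO_{b(e')}$, independence gives
\begin{align*}
g'\cS(\fS)\cap\cS(\fS)g
&=\bigl(g'\cO_{b(e')}\otimes N\otimes\cO_{b(e)}\bigr)\cap\bigl(\cO_{b(e')}\otimes N\otimes\cO_{b(e)}g\bigr)\\
&=g'\cO_{b(e')}\otimes N\otimes\cO_{b(e)}g=g'\cS(\fS)g .
\end{align*}
So $ag=g'zg$ for some $z\in\cS(\fS)$. Applying $\pi$ gives $g'yg=g'\pi(z)g$ in $\cF(\fS)$. Hence $y=\pi(z)\in\rS(\fS)$. Finally, $\bS_E(h)$ and $\bS_E(h')$ are units of $\rS(\fS_E)$, so $x\in\cL_E$.
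\end{proof}

\subsection{Polygon case}

\begin{proposition}\label{prop-polygon}
If $\fS$ is a disjoint union of polygons, then $\bigcap_\lambda\cL_\lambda=\rS(\fS)$.
\end{proposition}

\begin{proof}
We first show that crossing diagonals $e',e$ are independent. There are four distinct boundary edges such that $b(e)$ joins $c_1$ to $c_3$ and $b(e')$ joins $c_2$ to $c_4$. The arcs from $c_3$ to all other edges of its polygon form a saturated system of that polygon. It contains $b(e)$ and arcs $a_2,a_4$ ending on $c_2,c_4$. Add saturated systems of the other components. By Lemma~\ref{lem-product}, multiplication gives
\[
\cO_{a_2}\otimes\cO_{a_4}\otimes N_0\otimes\cO_{b(e)}\cong\cS(\fS)
\]
for some subspace $N_0$. The arcs $a_2,a_4,b(e')$ are the corner arcs of an embedded triangle with sides in $c_2,c_3,c_4$, and this embedding induces an algebra homomorphism. Any two corner arcs of $\bP_3$ form a saturated system. By Lemma~\ref{lem-product} for $\bP_3$, we may therefore replace $\cO_{a_2}\otimes\cO_{a_4}$ by $\cO_{b(e')}\otimes\cO_{a_2}$. So $(e',e)$ is independent.

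Let $x\in\bigcap_\lambda\cL_\lambda$. We show that $x\in\cL_E$ for every cut system $E$, by descending induction on $|E|$. If $E$ is not maximal, choose a triangulation containing $E$ and a further interior edge $e$. Let $e'$ be the flip of $e$, and apply Proposition~\ref{prop-remove}. For $E=\emptyset$ we get $x\in\rS(\fS)$. The other inclusion is clear.
\end{proof}

\subsection{General case}

\begin{lemma}\label{lem-independent}
Let $e,e'$ be disjoint interior ideal arcs such that every component of $\fS_{\{e,e'\}}$ contains a boundary edge of $\fS$. Then $(e',e)$ is independent.
\end{lemma}

\begin{proof}
The arcs $b(e),b(e')$ can be drawn disjoint. Their complementary regions correspond to the components of $\fS_{\{e,e'\}}$. If a component contains the edge $c$, then the corresponding region contains the initial puncture of $c$. So every region contains a puncture. Add corner arcs until every region contains exactly one, and then extend to a saturated system. Apply Lemma~\ref{lem-product} with $b(e')$ first and $b(e)$ last.
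\end{proof}

\begin{proposition}\label{prop-general}
For every $\fS$ we have $\bigcap_\lambda\cL_\lambda=\rS(\fS)$.
\end{proposition}

\begin{proof}
Let $x\in\bigcap_\lambda\cL_\lambda$. Call a set $E$ of disjoint interior ideal arcs \emph{non-separating} if $\fS_E$ has as many components as $\fS$. Such a set is a cut system. We show that $x\in\cL_E$ for every non-separating $E$, by induction on the first Betti number of $\fS_E$. The case $E=\emptyset$ gives the proposition.

Suppose that $\fS_E$ is a union of polygons. Every triangulation of $\fS_E$ comes from a triangulation $\lambda\supset E$ of $\fS$, and $\bS_\lambda$ factors through $\bS_E$. So $\bS_E(x)\in\rS(\fS_E)$ by Proposition~\ref{prop-polygon}.

Otherwise, let $\fS'$ be a component of $\fS_E$ that is not a polygon. We find disjoint ideal arcs $e,e'$ in $\fS'$, each non-separating, that satisfy the hypothesis of Lemma~\ref{lem-independent} in $\fS$. Then $x\in\cL_{E\cup\{e\}}\cap\cL_{E\cup\{e'\}}$ by induction, and Proposition~\ref{prop-remove} finishes the proof.

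{\bf Case 1}: the first Betti number of $\fS'$ is at least $2$. Choose $e,e'$ whose union does not separate $\fS'$. Then their union is non-separating in $\fS$.

{\bf Case 2}: $\fS'$ is an annulus. Choose a boundary edge $c$ of $\fS'$, taking a new one if there is any. Let $e,e'$ join the ends of $c$ to a puncture on the other boundary circle, so that $c,e,e'$ bound a triangle. Neither arc separates $\fS'$. Together they cut it into this triangle and a polygon $P$. If $c$ is new, then $\hat c$ is an edge of $P$, so $\{e,e'\}$ is non-separating in $\fS$. If $c$ is old, then $\fS'$ is a component of $\fS$. In that case the triangle contains $c$, and $P$ contains the edges of the other boundary circle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Theorems~\ref{thm-HW}(b) and~\ref{thm-inj} give $\rS(\fS)\subset\cU(\fS)$. Over a field, Propositions~\ref{prop-U-in-L} and~\ref{prop-general} give the reverse inclusion.

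To pass to an arbitrary domain $R$, let $C$ be the cokernel of $\tr\colon\rS(\fS)\to\bT_\lambda$ over $R_0$. The source, the target and the map commute with base change, and $\bT_\lambda$ is free. Theorem~\ref{thm-inj} over $R_0/\mathfrak p$ therefore shows that ${\rm Tor}_1^{R_0}(C,R_0/\mathfrak p)=0$ for every prime ideal $\mathfrak p$. Since $R_0$ is Noetherian, $C$ is flat. Hence $\bT_\lambda/\rS(\fS)=C\otimes_{R_0}R$ is torsion-free over $R$.

Let $x\in\cU(\fS)\subset\bT_\lambda$. By the result over the fraction field of $R$, we have $rx\in\rS(\fS)$ for some non-zero $r\in R$. So $x\in\rS(\fS)$, and $\rS(\fS)=\cU(\fS)$.

If each component has at least two punctures, then $\rS(\fS)\subset\cA(\fS)\subset\cU(\fS)$ by Theorem~\ref{thm-HW}(c) and the quantum Laurent phenomenon \cite[Corollary~5.2]{BZ}. The three algebras therefore coincide.
\end{proof}

\begin{thebibliography}{CHW26}

\bibitem[BFZ05]{BFZ} A.~Berenstein, S.~Fomin, A.~Zelevinsky, \emph{Cluster algebras III: Upper bounds and double Bruhat cells}, Duke Math. J. 126 (2005).

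\bibitem[BW11]{BW} F.~Bonahon, H.~Wong, \emph{Quantum traces for representations of surface groups in ${\rm SL}_2(\mathbb C)$}, Geom. Topol. 15 (2011).

\bibitem[BZ05]{BZ} A.~Berenstein, A.~Zelevinsky, \emph{Quantum cluster algebras}, Adv. Math. 195 (2005).

\bibitem[CHW26]{CHW} P.~Cao, M.~Huang, Z.~Wang, \emph{Quantum cluster algebra realization for stated ${\rm SL}_n$-skein algebras and rotation-invariant bases for polygons}, arXiv:2605.12114.

\bibitem[CL22]{CL} F.~Costantino, T.~T.~Q.~L\^e, \emph{Stated skein algebras of surfaces}, J. Eur. Math. Soc. 24 (2022).

\bibitem[CLS15]{CLS} I.~Canakci, K.~Lee, R.~Schiffler, \emph{On cluster algebras from unpunctured surfaces with one marked point}, Proc. Amer. Math. Soc. Ser. B 2 (2015).

\bibitem[FG06]{FG} V.~Fock, A.~Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

\bibitem[GS15]{GS} A.~Goncharov, L.~Shen, \emph{Geometry of canonical bases and mirror symmetry}, Invent. Math. 202 (2015).

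\bibitem[HW25]{HW} M.~Huang, Z.~Wang, \emph{Quantum cluster realization for projected stated ${\rm SL}_n$-skein algebras}, arXiv:2509.25938.

\bibitem[IO26]{IO} T.~Ishibashi, H.~Oya, \emph{Algebraic study of quantum configuration spaces of decorated flags}, arXiv:2609.02509.

\bibitem[IOS23]{IOS} T.~Ishibashi, H.~Oya, L.~Shen, \emph{$\mathscr A=\mathscr U$ for cluster algebras from moduli spaces of $G$-local systems}, Adv. Math. 431 (2023).

\bibitem[IY23]{IY} T.~Ishibashi, W.~Yuasa, \emph{Skein and cluster algebras of unpunctured surfaces for $\mathfrak{sl}_3$}, Math. Z. 303 (2023).

\bibitem[LS24]{LS} T.~T.~Q.~L\^e, A.~S.~Sikora, \emph{Stated ${\rm SL}(n)$-skein modules and algebras}, J. Topol. 17 (2024).

\bibitem[LY22]{LY22} T.~T.~Q.~L\^e, T.~Yu, \emph{Quantum traces and embeddings of stated skein algebras into quantum tori}, Selecta Math. 28 (2022).

\bibitem[LY23]{LY23} T.~T.~Q.~L\^e, T.~Yu, \emph{Quantum traces for $SL_n$-skein algebras}, arXiv:2303.08082.

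\bibitem[MQ23]{MQ} T.~Mandel, F.~Qin, \emph{Bracelets bases are theta bases}, arXiv:2301.11101.

\bibitem[Mul16]{Mul} G.~Muller, \emph{Skein and cluster algebras of marked surfaces}, Quantum Topol. 7 (2016).

\bibitem[Tra11]{Tr} T.~Tran, \emph{$F$-polynomials in quantum cluster algebras}, Algebr. Represent. Theory 14 (2011).

\end{thebibliography}

\end{document}
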